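\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The De Giorgi conjecture for the $p$-Laplacian]{Counterexamples to the De Giorgi conjecture for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Allen--Cahn equation $\Delta_pu=W'(u)$ in $\R^n$, with $W$ modelled on $(1-u^2)^p$. Savin, Sciunzi and Valdinoci \cite{SSV} proved that global minimizers are one-dimensional for $n\le7$, and that monotone solutions with limits $\pm1$ are one-dimensional for $n\le8$. These dimensions were known to be optimal for $p=2$. We show that they are optimal for every $p\in(1,\infty)$. We construct a smooth nonplanar solution in $\R^9$ with $\partial_9u>0$ and limits $\pm1$, and a global minimizer in $\R^8$ asymptotic to the Simons cone. The proof rests on a supersolution of the Jacobi operator of the Bombieri--De Giorgi--Giusti graph.
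\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Phase transitions with an interfacial energy of $p$-growth are described by the equation
\begin{equation}\label{AC}
\Delta_pu:=\operatorname{div}\left(|\nabla u|^{p-2}\nabla u\right)=W'(u)\quad\text{in }\R^n,\qquad |u|\le1 .
\end{equation}
Throughout the paper $1<p<\infty$ and
\[
W(u)=(1-u^2)^pV(u),\qquad V\in C^\infty([-1,1])\text{ even and positive}.
\]
The corresponding energy is $\int\frac1p|\nabla u|^p+W(u)$. A \emph{global minimizer} is a function whose energy cannot be lowered by a compactly supported change. For $n=1$, equation \eqref{AC} has an odd increasing heteroclinic solution $g$. A solution is \emph{one-dimensional} if it depends on a single linear coordinate.

For $p=2$, De Giorgi conjectured that solutions with $\partial_nu>0$ are one-dimensional, at least for $n\le8$. This was proved for $n=2$ by Ghoussoub--Gui \cite{GG} and for $n=3$ by Ambrosio--Cabr\'e \cite{AC}. Savin \cite{S} proved it for $n\le8$ under the condition
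\begin{equation}\label{lim}
\lim_{x_n\to\pm\infty}u(x_1,\dots,x_n)=\pm1,
\end{equation}
and showed that global minimizers are one-dimensional for $n\le7$. A proof without \eqref{lim} has recently been announced in \cite{O}. In the other direction, del Pino--Kowalczyk--Wei \cite{DKW} found a counterexample satisfying \eqref{lim} in $\R^9$. Liu--Wang--Wei \cite{LWW1} found nonplanar global minimizers in $\R^8$, using the solutions of Pacard--Wei \cite{PW}. Lee--Sarnataro \cite{LS} have now shown that the saddle solution is such a minimizer. We also mention the monotone solutions in $\R^5$ constructed in \cite{LWWW} for suitable anisotropic energies of quadratic growth.

For general $p$, symmetry in low dimensions was studied by Danielli--Garofalo \cite{DG} and Farina--Sciunzi--Valdinoci \cite{FSV}. Savin--Sciunzi--Valdinoci \cite{SSV} extended both theorems of Savin to every $p\in(1,\infty)$, for potentials modelled on $(1-u^2)^p$. To our knowledge, no counterexample to either statement was known for $p\ne2$ in any dimension. The constructions for $p=2$ invert a linearized operator, and those of \cite{JM,LWW1} also use the strong comparison principle. For $p\neq2$ the linearized operator degenerates or blows up, both at critical points and away from the interface, and no general strong comparison principle is available.

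The critical dimensions come from minimal surface theory. For $x\in\R^8$ put
\[
s=\sqrt{x_1^2+\dots+x_4^2},\qquad t=\sqrt{x_5^2+\dots+x_8^2},\qquad r=|x|,
\]
and write $X=(x,x_9)$ for points of $\R^9$. Bombieri--De Giorgi--Giusti \cite{BDG} proved that the Simons cone $\C=\{s=t\}$ minimizes area, and constructed an entire minimal graph $\Gamma=\{x_9=F(x)\}$ of cubic growth. We fix one such graph in Lemma \ref{graph}. Our results are the following.

\begin{theorem}\label{main}
Let $1<p<\infty$. For every sufficiently small $\e>0$, equation \eqref{AC} has a smooth solution $U:\R^9\to(-1,1)$ which satisfies $\partial_9U>0$ and \eqref{lim}, and is not one-dimensional. Moreover, $U$ is a global minimizer, and
\begin{equation}\label{close}
|U-g(d)|\le C\left(\e^{-1}+r\right)^{-0.2},
\end{equation}
where $d$ is the signed distance to $\e^{-1}\Gamma$, positive above it.
\end{theorem}

\begin{theorem}\label{main8}
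Let $1<p<\infty$. Equation \eqref{AC} has a global minimizer $u$ in $\R^8$ such that $u-g\big(\frac{s-t}{\sqrt2}\big)\to0$ as $|x|\to\infty$. In particular, $u$ is not one-dimensional.
\end{theorem}

Adding variables gives examples in all higher dimensions. Hence both dimension bounds of \cite{SSV} are sharp for every $p$. For $p=2$ we obtain a proof of the counterexample of \cite{DKW} that needs no Lyapunov--Schmidt reduction.

We now describe the proof. The radial Jacobi fields of $\C$ are $c_1r^{-2}+c_2r^{-3}$. Liu--Wang--Wei \cite{LWW2}, building on Cabr\'e \cite{C}, proved the stability of the saddle solution in $\R^8$ by writing down a positive supersolution of the linearized operator. Its main term has a weight whose exponent lies strictly between $2$ and $3$, and a second term repairs the region where the first one fails. We use an exponent in the same range, in a supersolution of similar form for the Jacobi operator of $\Gamma$. Our function is
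\begin{equation}\label{f}
f:=|X|^{0.7}\Psi(x)+12\,|X|^{-0.1}r^{-2},
\end{equation}
where $\Psi$ is homogeneous of degree $-2.8$ and equals $r^{-2.8}$ near $\C$. We shift the interface up and down by a small multiple of $f$, and obtain a subsolution and a supersolution of \eqref{AC}.

Weights with exponents in $(2,3)$ also appear in \cite{DKW}. There the error term $\tr A^3$, with $A$ the second fundamental form, is too large for them and has to be removed by solving a Jacobi equation. The factor $|X|^{0.7}$ makes $f$ large enough to absorb this term, while its total degree $-2.1$ stays between the two Jacobi rates. The expansion in Fermi coordinates follows \cite{DKW,PW}. Barriers around $\Gamma$ were used by Kamburov \cite{K} for a free boundary problem, and sliding along a foliation is the method of \cite{LWW1}. Two further arguments deal with the degeneracy of $\Delta_p$. They are given in Propositions \ref{touch} and \ref{strict}.

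Section 2 contains the estimates for the Jacobi operator. In Section 3 we construct the barriers. Theorem \ref{main} is proved in Section 4 and Theorem \ref{main8} in Section 5.

\section{Estimates for the Jacobi operator in $\R^8$ and $\R^9$}

We write $\jb{x}=(1+|x|^2)^{1/2}$, and $a\approx b$ means that $a/b$ is bounded above and below by positive constants. For a minimal hypersurface $M$ with unit normal $\nu$, let $A=D\nu$ and $J=\Delta_M+|A|^2$. The nonzero principal curvatures of $\C$ are $\pm1/r$, each of multiplicity three. Hence on $\C$
\begin{equation}\label{cone}
|A|^2=6r^{-2},\qquad \tr A^3=0,\qquad Jr^{-\beta}=(\beta-2)(\beta-3)r^{-\beta-2}.
\end{equation}

Let $M$ be a smooth connected properly embedded minimal hypersurface in $\R^8$ or $\R^9$, and let $\psi>0$ be a smooth function on $M$. In both cases $x$ stands for the first eight coordinates. We call the pair $(M,\psi)$ \emph{admissible} if the following hold.
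\begin{enumerate}
\item[(A1)] In the ball of radius $c\jb x$ about any of its points, $M$ is a graph of slope at most $1$ over its tangent plane, and $|\nabla^jA|\le C_j\jb x^{-1-j}$ for all $j\geq0$.
\item[(A2)] $J\psi\le-c\jb x^{-2}\psi$, and $|\nabla^j\psi|\le C\jb x^{-j}\psi$ for $j=1,2$.
\item[(A3)] $\jb x^{-2.8}+\jb x^{2.2}|\tr A^3|\le C\psi$, and $\psi\le C\jb x^{-0.2}$.
\end{enumerate}
The aim of this section is to produce one admissible pair in each dimension. We shall use two classical results.

\begin{theorem}[\cite{BDG}; Theorems 2.1 and 3.2 of \cite{HS}]\label{HS}
There is a smooth connected area minimizing hypersurface $S\subset\{s>t\}$ which meets every ray from the origin in $\{s>t\}$ exactly once, and transversally. Outside a compact set, $S$ is the normal graph over $\C$ of a function $(c_0+o(1))r^{-2}$ with $c_0>0$. Every nonempty area minimizing boundary contained in $\{s\ge t\}$ is either $\C$ or a dilate of $S$.
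\end{theorem}

The dilates of $S$ and their images under the exchange of $(x_1,\dots,x_4)$ and $(x_5,\dots,x_8)$ will be called \emph{leaves}. We orient $S$ so that $x\cdot\nu>0$. By Schauder estimates the asymptotics above can be differentiated. Thus $S$ satisfies (A1), and on $S$
\begin{equation}\label{Sest}
x\cdot\nu\approx r^{-2},\qquad |A|^2=6r^{-2}+O(r^{-5}),\qquad \tr A^3=O(r^{-6}).
\end{equation}

\begin{theorem}[\cite{BDG}]\label{BDG}
There are constants $\alpha>1$, $\Lambda>0$ and a function $H\in C^1([0,\infty))\cap C^2((0,\infty))$, with $H(0)=0$, $H'\ge1$ and $H'(\infty)=1$, such that
\[
F_0=(s^2-t^2)r,\qquad F_1=H(q),\quad q=(s^2-t^2)\Big(1+r+\Lambda r\Big|\frac{s^2-t^2}{r^2}\Big|^{\alpha-1}\Big),
\]
are respectively a subsolution and a supersolution of the minimal surface equation in $\{s>t\}$.
\end{theorem}

We repeat the construction of the graph, because we need a lower bound for its gradient.

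\begin{lemma}\label{graph}
The minimal surface equation in $\R^8$ has an entire solution $F=F(s,t)=-F(t,s)$ with $F_0\le F\le C\jb x^3$ in $\{s\ge t\}$ and
\begin{equation}\label{steep}
r|\nabla F|\ge|F|-C_0\quad\text{in }\R^8 .
\end{equation}
\end{lemma}

\begin{proof}
Extend $F_1$ oddly across $\C$. Let $F^R$ solve the Dirichlet problem in $B_R$ with boundary values $F_1$. By uniqueness $F^R$ has the stated symmetries, so it vanishes on $\C$. By comparison, $F_0\le F^R\le F_1$ in $B_R\cap\{s>t\}$.

In $\{s>t\}$ we have $x\cdot\nabla q\ge2q$. Therefore
\[
x\cdot\nabla F_1\ge2q\ge F_1-C_0
\]
for some $C_0>0$. This says that $\lambda\mapsto(F_1(\lambda x)-C_0)/\lambda$ is nondecreasing. For $\lambda>1$, the solution $(F^R(\lambda x)-C_0)/\lambda+C_0$ is then at least $F_1\geq F^R$ on $\partial B_{R/\lambda}\cap\{s>t\}$. It is also positive on $\C$. Hence it lies above $F^R$ in $B_{R/\lambda}\cap\{s>t\}$. Differentiating at $\lambda=1$ gives $x\cdot\nabla F^R\ge F^R-C_0$ in $B_R\cap\{s>t\}$. The interior gradient estimate \cite[Chapter 16]{GT} allows us to let $R\to\infty$ along a subsequence.
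\end{proof}

From now on $\Gamma$ is the graph of this $F$, with the upward normal. The function $\nu_9=(1+|\nabla F|^2)^{-1/2}$ is positive and satisfies $J\nu_9=0$. On $\Gamma$ we have
\begin{equation}\label{height}
|X|\le C\jb x^3,\qquad |s-t|\,r^2\le|F_0|\le|x_9| .
\end{equation}

\begin{lemma}\label{geometry}
The graph $\Gamma$ has the following properties.
\begin{enumerate}
\item[(i)] It satisfies {\rm(A1)}.
\item[(ii)] Let $X_j=(x_j,\zeta_j)\in\Gamma$ with $r_j=|x_j|\to\infty$. Along a subsequence, $(\Gamma-\zeta_je_9)/r_j$ converges smoothly on compact subsets of $\{x\ne0\}$ to $M\times\R$, where $M$ is $\C$ or a leaf. If $|X_j|/r_j$ is bounded, then $M=\C$.
\item[(iii)] $|\tr A^3|\le C\jb X\jb x^{-6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the compactness and regularity theory of minimizing boundaries \cite{Gi}. The rescaled graphs in (ii) minimize area. A subsequence converges to an $O(4)\times O(4)$-invariant minimizing boundary $\Sigma$, which contains a point with $r=1$. The singular set of $\Sigma$ is invariant and has dimension at most $1$, while the orbit of a point with $x\neq0$ has dimension at least $3$. So $\Sigma$ is smooth in $\{x\ne0\}$, and there the convergence is smooth with multiplicity one. Since the sequence was arbitrary and $\Gamma\cap\{r\le R\}$ is compact for every $R$, this proves (i).

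If $|X_j|/r_j$ is bounded, \eqref{height} gives $\Sigma=\C\times\R$. Otherwise we may assume, by symmetry, that $\zeta_j/r_j\to+\infty$. Then \eqref{steep} shows that $\nu_9\to0$ on bounded parts of the rescaled graphs. These parts lie over $\{F>0\}=\{s>t\}$. Hence $\Sigma=M\times\R$, where $M$ is a minimizing boundary in $\{s\ge t\}$. Theorem \ref{HS} gives (ii).

In view of (i), it suffices to prove (iii) when $r$ is large and $|X|\le\delta r^3$ with $\delta$ small. By \eqref{height}, the part of $\Gamma$ in $B_{cr}(X)$ lies within distance $C|X|r^{-2}\le C\delta r$ of $\C\times\R$. By (i), it is a normal graph of small slope over $\C\times\R$ in a smaller ball. Both hypersurfaces are minimal, so Schauder estimates show that their second fundamental forms differ by $O(|X|r^{-4})$. Now (iii) follows from \eqref{cone}.
\end{proof}

The next lemma allows us to correct a supersolution on a compact set.

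\begin{lemma}\label{green}
Let $M$ be connected, and let $w,k$ be positive smooth functions on $M$. Suppose that $Jw=0$, that $Jk\le0$ outside a nonempty compact set $K$, and that $\inf k/w=0$. Then for every nonnegative $\xi\in C_c^\infty(M)$ there is a solution of $Jv=-\xi$ with $0\le v\le Ck$.
\end{lemma}

\begin{proof}
Consider $\mathcal L\sigma:=w^{-1}J(w\sigma)=w^{-2}\operatorname{div}(w^2\nabla\sigma)$. If $0<c<\min_Kk/w$, then $\min\{k/w,c\}$ is a nonconstant positive supersolution of $\mathcal L$. Hence $\mathcal L$ has a positive Green function \cite[Theorem 5.1]{Gr}. Consequently the solutions $\sigma_j$ of $\mathcal L\sigma_j=-\xi/w$ with zero boundary values on an exhaustion of $M$ increase to a finite limit. They are uniformly bounded on $K\cup\operatorname{supp}\xi$. The maximum principle outside this set gives $\sigma_j\le Ck/w$. Take $v=w\lim\sigma_j$.
\end{proof}

If $M$ satisfies (A1), the Harnack inequality and Schauder estimates give
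\begin{equation}\label{schauder}
|\nabla^jv|\le C_j\jb x^{-j}v
\end{equation}
for every positive $v$ that solves $Jv=0$ outside a compact set.

Fix an even smooth function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

\begin{lemma}\label{Psi}
There is a smooth positive function $\Psi$ on $\R^8\setminus\{0\}$, homogeneous of degree $-2.8$ and equal to $r^{-2.8}$ in a conical neighbourhood of $\C$, such that $J\Psi\le-cr^{-4.8}$ on $\C$ and on every leaf.
\end{lemma}

\begin{proof}
On $S$ we have, as $r\to\infty$,
\[
Jr^{-2.8}=(-0.16+o(1))r^{-4.8},\qquad Jr^{-2.9}=(-0.09+o(1))r^{-4.9}.
\]
Take $\xi=1$ on the compact set where $Jr^{-2.8}\ge-0.1\,r^{-4.8}$. By \eqref{Sest}, Lemma \ref{green} applies with $w=x\cdot\nu$ and $k=r^{-2.9}$. For the resulting $v$ and a large constant $N$,
\[
J(r^{-2.8}+Nv)\le-0.1\,r^{-4.8}\quad\text{on }S.
\]
Put $\Psi=r^{-2.8}+N\chi(r/L)v$ on $S$. By \eqref{schauder}, the cutoff produces an error $O(r^{-4.9})$ supported in $\{L\le r\le2L\}$. This error is absorbed when $L$ is large. Extend $\Psi$ to $\{s>t\}$ by homogeneity, and to $\{s<t\}$ by symmetry. Near $\C$ the extension equals $r^{-2.8}$, so it is smooth across $\C$. The inequality follows by scaling on the leaves, and from \eqref{cone} on $\C$.
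\end{proof}

\begin{proposition}\label{pairs}
The pair $(S,\Psi)$ is admissible. There is also an admissible pair $(\Gamma,\psi)$ with $\psi\approx\jb X^{0.7}\jb x^{-2.8}$.
\end{proposition}

\begin{proof}
The first statement follows from Lemma \ref{Psi} and \eqref{Sest}. For the second, let $f$ be given by \eqref{f}. Note that $f\approx|X|^{0.7}r^{-2.8}$.

We first compute on $\C\times\R$. For a function $k(r,x_9)$,
\[
J(r^{-2}k)=r^{-2}\Big(k_{rr}+\frac2rk_r+k_{x_9x_9}\Big).
\]
The operator on the right is the Laplacian of $\R^3\times\R$. Taking $k=|X|^{0.7}r^{-0.8}+12|X|^{-0.1}$ and writing $\omega=r/|X|\in(0,1]$, we find
\[
Jf=r^{-2}|X|^{-2.1}\left(-0.16\,\omega^{-2.8}+0.77\,\omega^{-0.8}-2.28\right).
\]
For $\omega\le0.3$ we have $0.77\,\omega^{-0.8}\le0.08\,\omega^{-2.8}$. For $\omega\ge0.3$ we have $0.77\,\omega^{-0.8}\le2.28$. Hence
\begin{equation}\label{model}
Jf\le-0.08\,|X|^{0.7}r^{-4.8}\quad\text{on }\C\times\R .
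\end{equation}

We claim that there are $c,R_0>0$ such that
\begin{equation}\label{outer}
Jf\le-c|X|^{0.7}r^{-4.8},\qquad J\Psi\le-cr^{-4.8}\qquad\text{on }\Gamma\cap\{r\ge R_0\}.
\end{equation}
It is enough to check this along the sequences of Lemma \ref{geometry}(ii). The second inequality follows from Lemma \ref{Psi}, since $\Psi$ is homogeneous and independent of $x_9$. If $|X_j|/r_j$ is bounded, the first follows from \eqref{model} and the homogeneity of $f$. If $|X_j|/r_j\to\infty$, then
\[
|X_j|^{-0.7}r_j^{2.8}f(r_jx,\zeta_j+r_jx_9)\to\Psi(x)\quad\text{in }C^2_{\rm loc}(\{x\ne0\}),
\]
and we use Lemma \ref{Psi} again. This proves \eqref{outer}.

Change $f$ and $\Psi$ on $\Gamma\cap\{r<R_0\}$ so that they are smooth and positive on $\Gamma$. We have $\inf\Psi/\nu_9=0$. Otherwise $|\nabla F|\ge cr^{2.8}$ for large $r$. Following a gradient line of $F$ for a length $R/2$ from a point with $r=R$ would then contradict $|F|\le C\jb x^3$. So Lemma \ref{green} applies with $w=\nu_9$, $k=\Psi$, and $\xi=1$ on $\{r\le R_0\}$. For large $N$, the function $\psi=f+Nv$ is comparable to $\jb X^{0.7}\jb x^{-2.8}$. It satisfies (A2) by \eqref{outer} and \eqref{schauder}.

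Finally, \eqref{height} gives $c\jb x^{-2.8}\le\psi\le C\jb x^{-0.7}$. Together with Lemma \ref{geometry}(iii), it also gives
\[
\jb x^{2.2}|\tr A^3|\le C\psi\,\jb X^{0.3}\jb x^{-1}\le C\psi .
\]
This is (A3).
\end{proof}

\section{Construction of sub- and supersolutions}

We begin with some facts about \eqref{AC}. Solutions are locally $C^{1,\alpha}$ with uniform bounds, for some $\alpha\in(0,1)$ \cite{Di,T}. They are smooth wherever $\nabla u\ne0$. Extending $W$ by zero and truncating, one sees that minimizers with values in $[-1,1]$ solve \eqref{AC}. We fix $u_0\in(0,1)$ such that
\begin{equation}\label{convex}
W''(u)\approx(1-u)^{p-2},\qquad -W'(u)\approx(1-u)^{p-1}\qquad\text{for }u_0\le u<1 .
\end{equation}

With $p'=p/(p-1)$, the heteroclinic solution satisfies $g'=(1-g^2)(p'V(g))^{1/p}$ and $g(0)=0$. Hence $g'(z)\approx1-|g(z)|\approx e^{-k_0|z|}$ for some $k_0>0$, and $\log(1-g)$ is Lipschitz. The function $\kappa:=-(p-1)g''/g'$ is odd, and is bounded together with all its derivatives. If $\varphi$ is smooth and $\nabla\varphi\ne0$, then
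\begin{equation}\label{change}
\Delta_pg(\varphi)-W'(g(\varphi))=g'(\varphi)^{p-1}|\nabla\varphi|^{p-2}\,\mathcal N[\varphi],
\end{equation}
where
\[
\mathcal N[\varphi]:=\Delta\varphi+(p-2)\frac{D^2\varphi(\nabla\varphi,\nabla\varphi)}{|\nabla\varphi|^2}-\kappa(\varphi)\left(|\nabla\varphi|^2-|\nabla\varphi|^{2-p}\right).
\]

The linearization of $\mathcal N$ at the one-dimensional solution $\varphi=z$ is
\[
\mathcal D\eta:=(p-1)\eta''-p\kappa\eta'=(p-1)(g')^{-p}\left((g')^p\eta'\right)' .
\]
Suppose that $k$ is odd and grows at most polynomially, together with all its derivatives. Then $\mathcal D\eta=k$ has a solution with the same properties, given by
\[
\eta(0)=0,\qquad \eta'(z)=-\frac{g'(z)^{-p}}{p-1}\int_z^\infty(g')^pk .
\]
Indeed, the integral is an even function of $z$, because $(g')^pk$ is odd. Define $q_p$ by
\[
(1+\tau)^2-(1+\tau)^{2-p}=p\tau+q_p\tau^2+O(\tau^3).
\]
We can then choose odd functions $\eta_1,\dots,\eta_4$ with
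\begin{equation}\label{eta}
\begin{gathered}
\mathcal D\eta_1=z,\qquad \mathcal D\eta_2=z^3,\qquad \mathcal D\eta_3=-\eta_1,\\
\mathcal D\eta_4=z\eta_1'+q_p\kappa(\eta_1')^2+p\kappa'\eta_1\eta_1' .
\end{gathered}
\end{equation}

Now let $(M,\psi)$ be an admissible pair, and let $\e$ be small. All constants below are independent of $\e$. We work on $M_\e=\e^{-1}M$, and $A,J,\nu$ now refer to $M_\e$. Put
\[
\rho=(\e^{-2}+r^2)^{1/2},\qquad h(y)=\e^{1/2}\psi(\e y),\qquad b=|A|^2 .
\]
By scaling (A1)--(A3), for small $\e$ we have on $M_\e$
\begin{equation}\label{scaled}
\begin{gathered}
|\nabla^jA|\le C_j\rho^{-1-j},\qquad |\nabla^jh|\le C\rho^{-j}h\ \ (j=1,2),\qquad Jh\le-c\rho^{-2}h,\\
\rho^{-2.8}\le h\le\rho^{-0.2},\qquad |\tr A^3|\le\rho^{-2.2}h .
\end{gathered}
\end{equation}
Let $d$ be the signed distance to $M_\e$. In the tube $|d|\le2\log^2\rho$ we use the Fermi coordinates $X=y+d\,\nu(y)$, with $y\in M_\e$. There $\rho(X)\approx\rho(y)$. The symbol $O_*(a)$ denotes a quantity bounded by $Ca\log^N\!\rho$ for some $N$. Define
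\[
\theta(y,z)=b\,\eta_1(z)+\tr A^4\,\eta_2(z)+(\Delta_{M_\e}b)\,\eta_3(z)+b^2\eta_4(z),
\]
and, on the whole space,
\begin{align*}
\varphi^\pm&=d+\chi\big(d/\log^2\rho\big)\big(\pm h(y)+\theta(y,d\pm h(y))\big),\\
\varphi^0&=d+\chi\big(d/\log^2\rho\big)\,b(y)\,\eta_1(d).
\end{align*}
These functions are $2$-Lipschitz. Since
\[
\theta(y,d\pm h)=b\,\eta_1(d)+O_*(\rho^{-2}h+\rho^{-4}),
\]
we get from \eqref{scaled} that
\begin{equation}\label{order}
\varphi^-\le\varphi^0\le\varphi^+,\qquad |\varphi^\pm-d|\le C\rho^{-0.2}.
\end{equation}

\begin{lemma}\label{expansion}
For small $\e$, we have $\mathcal N[\varphi^-]\ge c\rho^{-2}h$ in the region $|d|<\log^2\rho$.
\end{lemma}

\begin{proof}
Write $z=d-h(y)$, so that $\varphi:=\varphi^-=z+\theta(y,z)$. Let $\mathcal E$ denote any term of size
\[
O_*\left(\rho^{-2}h^2+\rho^{-3}h+\rho^{-5}+|\tr A^3|\right).
\]
By \eqref{scaled}, $\mathcal E=O_*(\rho^{-2.2}h)$.

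We have $\varphi_d=1+\theta_z$ and $\varphi_{dd}=\theta_{zz}$. The tangential gradient of $\varphi$ is $O_*(\rho^{-1}h+\rho^{-3})$. The mixed components of $D^2\varphi$ are $O_*(\rho^{-2})$, and the tangential ones are $O_*(\rho^{-1})$. Therefore
\[
|\nabla\varphi|=1+\theta_z+\mathcal E,\qquad \frac{D^2\varphi(\nabla\varphi,\nabla\varphi)}{|\nabla\varphi|^2}=\theta_{zz}+\mathcal E .
\]
Since $\theta=b\eta_1+O_*(\rho^{-4})$, Taylor's formula gives
\[
\kappa(\varphi)\left(|\nabla\varphi|^2-|\nabla\varphi|^{2-p}\right)=p\kappa\theta_z+b^2\left(q_p\kappa(\eta_1')^2+p\kappa'\eta_1\eta_1'\right)+\mathcal E,
\]
where the functions on the right are evaluated at $z$.

Next, $\Delta\varphi=\varphi_{dd}+(\Delta d)\varphi_d+\Delta_d\varphi$. Here $\Delta_d$ is the Laplacian of the parallel hypersurface, whose metric is $(I+dA)^2$. As $\tr A=0$,
\begin{align*}
\Delta d=\tr\left(A(I+dA)^{-1}\right)&=-db+d^2\tr A^3-d^3\tr A^4+O_*(\rho^{-5})\\
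&=-zb-hb-z^3\tr A^4+\mathcal E .
\end{align*}
Thus $(\Delta d)\theta_z=-zb^2\eta_1'+\mathcal E$. On a function of $y$, the operator $\Delta_d-\Delta_{M_\e}$ is bounded by $C|d|(\rho^{-1}|\nabla^2\cdot|+\rho^{-2}|\nabla\cdot|)$. Hence
\[
\Delta_d\varphi=-\Delta_{M_\e}h+\eta_1\Delta_{M_\e}b+\mathcal E .
\]
Adding these identities, we obtain
\begin{align*}
\mathcal N[\varphi]={}&-Jh+\mathcal D\theta-zb-z^3\tr A^4+\eta_1\Delta_{M_\e}b\\
&-b^2\left(z\eta_1'+q_p\kappa(\eta_1')^2+p\kappa'\eta_1\eta_1'\right)+\mathcal E .
\end{align*}
By \eqref{eta}, this equals $-Jh+\mathcal E$. Since $-Jh\ge c\rho^{-2}h$ and $\rho\ge\e^{-1}$, the lemma follows.
\end{proof}

Our barriers are
\[
\underline u:=g(\varphi^-)-m,\qquad \overline u:=g(\varphi^+)+m,\qquad\text{where } m:=\rho^{-5}.
\]
Reversing $\nu$ exchanges $\underline u$ and $-\overline u$, because $g$ and the $\eta_i$ are odd. It is therefore enough to study $\underline u$.

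Far from $M_\e$ the gradient of $\underline u$ may vanish, and we cannot control $\Delta_p\underline u$ pointwise. There we shall use the following estimate instead.

\begin{lemma}\label{decay}
There is $\ell=\ell(n,p,W)$ with the following property. Let $Z$ be open, let $u\in C(\overline Z)$ solve \eqref{AC} in $Z$, let $X_0\in Z$, and let $0<\sigma\le(1-u_0)/2$. If $1-u\le1.5\,\sigma$ in $\overline Z\cap\overline{B_\ell(X_0)}$ and $1-u\le0.7\,\sigma$ on $\partial Z\cap\overline{B_\ell(X_0)}$, then $1-u(X_0)\le0.7\,\sigma$.
\end{lemma}

\begin{proof}
The function $v=1-u$ solves $\Delta_pv=k(v)$, where $k(v)=-W'(1-v)$. By \eqref{convex}, $k$ is increasing on $[0,1-u_0]$ and $k(v)\ge cv^{p-1}$ there. Let
\[
\beta=\sigma\big(0.7+(|X-X_0|/\ell)^{p'}\big).
\]
Then $\Delta_p\beta=n(p'\sigma)^{p-1}\ell^{-p}\le k(\beta)$ in $B_\ell(X_0)$, provided $\ell$ is large. Also $v\le\beta$ on the boundary of $Z\cap B_\ell(X_0)$. The weak comparison principle gives $v(X_0)\le\beta(X_0)$.
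\end{proof}

\begin{proposition}\label{touch}
Let $\e$ be small, let $Z$ be a bounded open set, and let $u\in C(\overline Z)$ solve \eqref{AC} in $Z$. If $u\ge\underline u$ in $Z$ and $u\ge\underline u+m/2$ on $\partial Z$, then $u>\underline u$ in $\overline Z$.
\end{proposition}

\begin{proof}
Suppose that $u(X_0)=\underline u(X_0)$ at some $X_0\in Z$. Write $G=g(\varphi^-)$ and $m_0=m(X_0)$. Since $\log(1-G)$ is Lipschitz, there is $\delta\in(0,1)$, independent of $\e$, such that $1-G(X_0)<\delta m_0$ implies $1-G\le0.1\,m_0$ in $\overline{B_\ell(X_0)}$. For small $\e$ we also have $m\le1.1\,m_0$ in this ball. We distinguish three cases.

If $1+G(X_0)<\delta m_0$, then $\underline u(X_0)<-1$, which is impossible.

If $1-G(X_0)<\delta m_0$, then $1-u\le1.2\,m_0$ in $\overline Z\cap\overline{B_\ell(X_0)}$, and $1-u\le0.65\,m_0$ on $\partial Z\cap\overline{B_\ell(X_0)}$. Lemma \ref{decay} gives $1-u(X_0)\le0.7\,m_0$. This contradicts $1-\underline u(X_0)\ge m_0$.

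It remains to consider the case $1-|G(X_0)|\ge\delta m_0$. Then $|d(X_0)|\le C\log\rho$, so Lemma \ref{expansion} applies at $X_0$. Put $\gamma=g'(\varphi^-(X_0))$, so that $\gamma\approx1-|G(X_0)|$. At $X_0$,
\[
|\nabla G|\approx\gamma\ge cm_0,\qquad |D^2G|\le C\gamma,\qquad |\nabla m|+|D^2m|\le Cm_0/\rho .
\]
In particular $\nabla u=\nabla\underline u\ne0$ at $X_0$. Hence $|u(X_0)|<1$, and $u$ is smooth near $X_0$. Moreover
\[
|\Delta_p\underline u-\Delta_pG|\le C\gamma^{p-2}m_0/\rho\quad\text{at }X_0 .
\]
By \eqref{change} and Lemma \ref{expansion}, at this point
\begin{equation}\label{gain}
\Delta_p\underline u-W'(\underline u)\ge c\gamma^{p-1}\rho^{-2}h+\int_{G-m_0}^GW''-C\gamma^{p-2}\frac{m_0}\rho .
\end{equation}
If $|G|\le(1+u_0)/2$, then $\gamma\approx1$. The last two terms are then $O(\rho^{-5})$, while the first is at least $c\rho^{-4.8}$. If $|G|>(1+u_0)/2$, then $W''>0$ on $[G-m_0,G]\subset(-1,1)$. On $[G-m_0/2,G]$ the distance to $\{\pm1\}$ is comparable to $\gamma$. By \eqref{convex}, the integral is therefore at least $c\gamma^{p-2}m_0$.

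In both situations the right side of \eqref{gain} is positive for small $\e$. On the other hand, $u-\underline u$ has a minimum at $X_0$. Hence $\Delta_p\underline u\le\Delta_pu=W'(\underline u)$ there, a contradiction.
\end{proof}

We shall use Proposition \ref{touch} as a sliding principle. Suppose that a continuous family of such barriers satisfies the boundary inequality, and that one member is less than $-1$ on $\overline Z$. Then every member lies below $u$.

\section{Monotone solutions in dimension $9$}

In this section $(M,\psi)=(\Gamma,\psi)$. Since $\Gamma$ is an entire graph, $d$ is nondecreasing in $x_9$. It tends to $\pm\infty$ as $x_9\to\pm\infty$, locally uniformly in $x$. Note also that $\rho$ and $m$ do not depend on $x_9$.

\begin{lemma}\label{mono}
For small $\e$, the function $\varphi^0$ is nondecreasing in $x_9$.
\end{lemma}

\begin{proof}
We only need to consider the tube. Let $T=e_9-\nu_9\nu$ be the tangential part of $e_9$. Then $\nabla\nu_9=AT$, and the Codazzi equation gives $\nabla^2\nu_9=\nabla_TA-\nu_9A^2$. Applying \eqref{schauder} to $\nu_9$, we obtain
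\[
|AT|\le C\rho^{-1}\nu_9,\qquad |\nabla_Tb|\le C\rho^{-3}\nu_9 .
\]
In Fermi coordinates, $\partial_9d=\nu_9(y)$ and
\[
\partial_9y=(I+dA)^{-1}T=T-d(I+dA)^{-1}AT .
\]
Hence $\partial_9(b(y))=O_*(\rho^{-3}\nu_9)$, and $\partial_9\varphi^0=\nu_9\,(1+O_*(\rho^{-2}))>0$.
\end{proof}

\begin{proposition}\label{exist}
For small $\e$ there is a global minimizer $U$ with $\underline u\le U\le\overline u$, $|U|<1$ and $\partial_9U\ge0$. It satisfies \eqref{lim}, locally uniformly in $x$.
\end{proposition}

\begin{proof}
Fix $R$, and let $B_R$ denote the ball in $\R^8$. Put $\delta_R=\frac12\min_{\overline{B_R}}m$, and let $B$ be the truncation of $(1+\delta_R)g(\varphi^0)$ to $[-1,1]$. On $\overline{B_R}\times\R$, the function $B$ is Lipschitz and nondecreasing in $x_9$, and $|B-g(\varphi^0)|\le m/2$. Choose $L\ge R$ such that $B=\pm1$ there for $\pm x_9\ge L$, and let $Z=B_R\times(-L,L)$.

Consider the functions $v:B_R\times\R\to[-1,1]$ with $v-B\in W_0^{1,p}(Z)$ and $v=B$ outside $Z$. The set of energy minimizers in this class is nonempty and compact in $L^p(Z)$. Let $u_R$ be a minimizer for which $\int_Zu_R$ is largest. It solves \eqref{AC} in $Z$. It is continuous on $\overline Z$, because $Z$ and $B$ are Lipschitz.

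For $\tau>0$ put $u_R^\tau=u_R(\cdot+\tau e_9)$. Then $\min\{u_R,u_R^\tau\}$ belongs to the class above, and $\max\{u_R,u_R^\tau\}$ belongs to its translate by $-\tau e_9$. The sum of their energies is twice the minimum, so both are minimizers. By the choice of $u_R$, we get $\max\{u_R,u_R^\tau\}=u_R^\tau$. Thus $u_R$ is nondecreasing in $x_9$.

By Lemma \ref{mono} and \eqref{order}, for every $\tau\ge0$ we have
\[
B\ge g(\varphi^0)-m/2\ge\underline u(\cdot-\tau e_9)+m/2\quad\text{on }\partial Z .
\]
For large $\tau$, $\underline u(\cdot-\tau e_9)<-1$ on $\overline Z$. Sliding $\tau$ down to $0$, we obtain $u_R\ge\underline u$. In the same way $u_R\le\overline u$. Along a sequence $R\to\infty$, $u_R$ converges in $C^1_{\rm loc}$ to a global minimizer $U$ with $\underline u\le U\le\overline u$ and $\partial_9U\ge0$. This function is not constant. Hence $|U|<1$, by \eqref{convex} and the strong maximum principle of V\'azquez \cite{V}.

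The limit $U^+=\lim_{x_9\to+\infty}U$ is an entire solution, and $a:=\sup(1-U^+)\le\e^5$. If $a>0$, Lemma \ref{decay} with $\sigma=a/1.5$, applied at every point, gives $a\le0.7\,a/1.5$. Hence $a=0$. The other limit is treated in the same way, and Dini's theorem gives local uniformity.
\end{proof}

Estimate \eqref{close} now follows from \eqref{order}. It remains to prove that the monotonicity is strict. The linearized equation is of no direct use at critical points of $U$, so we first treat the region where there are none.

\begin{lemma}\label{near}
For each $u_1\in(0,1)$ there is $\rho_*(u_1)$, independent of $\e$, such that $\partial_9U>0$ wherever $|U|\le u_1$ and $\rho\ge\rho_*(u_1)$.
\end{lemma}

\begin{proof}
Choose $T_1$ with $g(T_1)>u_1$. Let $X$ be such a point, with $\rho$ large. By \eqref{close}, $|d(X)|\le T_1$. Let $I$ be the vertical segment through $X$ on which $|d|\le T_1$; the function $\rho$ is constant on $I$. Interpolating between \eqref{close} and the uniform $C^{1,\alpha}$ bound, we see that $\nabla U-g'(d)\nabla d$ is as small as we wish on $I$. Thus $\nabla U\ne0$ on $I$. In a neighbourhood of $I$, the function $\partial_9U\ge0$ therefore solves a linear elliptic equation with smooth coefficients. It does not vanish identically on $I$, since $U$ has opposite signs at the endpoints. The strong maximum principle gives $\partial_9U>0$ on $I$.
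\end{proof}

\begin{proposition}\label{strict}
For small $\e$ we have $\partial_9U>0$ in $\R^9$.
\end{proposition}

\begin{proof}
Take $\e\le1/\rho_*(u_0)$, so that $\partial_9U>0$ wherever $|U|\le u_0$. Let $X_0$ be a point with $U(X_0)>u_0$. The case $U(X_0)<-u_0$ follows by applying the same argument to $-U(x,-x_9)$. Choose $u_1\in(U(X_0),1)$ and $R\ge\rho_*(u_1)$ such that $X_0$ belongs to
\[
D=\{u_0<U<u_1,\ r<R\}.
\]
By Proposition \ref{exist}, $D$ is bounded. Its boundary is contained in $K\cup\{U=u_1\}$, where
\[
K=\{U=u_0,\ r\le R\}\cup\{u_0\le U\le u_1,\ r=R\}.
\]
The set $K$ is compact, and $\partial_9U>0$ on $K$ by Lemma \ref{near}. Hence there is $c_1>0$ such that $U^\tau:=U(\cdot+\tau e_9)\ge U+c_1\tau$ on $K$, for all small $\tau>0$.

We compare $U^\tau$ with a function of $U$. On $[u_0,u_1]$ we have $W'<0<W''$. Choose $N$ with $(p-1)N|W'|>W''$ on this interval, and put
\[
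\beta(u)=e^{-Nu}-e^{-Nu_1},\qquad \Theta(u)=u+c_1\tau\beta(u).
\]
For small $\tau$, $\Theta$ is increasing and convex, and maps $[u_0,u_1]$ into itself. Since $0\le\beta\le1$ and $\beta(u_1)=0$, we have $\Theta(U)\le U^\tau$ on $\partial D$. Moreover, uniformly on $[u_0,u_1]$,
\[
(\Theta')^{p-1}W'-W'\circ\Theta=c_1\tau\left((p-1)\beta'W'-\beta W''\right)+O(\tau^2)>0 .
\]
Therefore, in the weak sense in $D$,
\[
\Delta_p\Theta(U)=\Theta'(U)^{p-1}W'(U)+(p-1)\Theta'(U)^{p-2}\Theta''(U)|\nabla U|^p\ge W'(\Theta(U)).
\]
Subtract the equation for $U^\tau$, and test with $(\Theta(U)-U^\tau)^+$. Where this function is positive, we have $u_0\le U^\tau<\Theta(U)\le u_1$, and so $W'(\Theta(U))\ge W'(U^\tau)$. The strict monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ then gives $\Theta(U)\le U^\tau$ in $D$. Letting $\tau\to0$, we conclude that
\[
\partial_9U(X_0)\ge c_1\beta(U(X_0))>0 .\qedhere
\]
\end{proof}

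\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{strict}, $U$ has no critical points, so it is smooth. It only remains to show that $U$ is not one-dimensional. By \eqref{height} and \eqref{close}, $U(\lambda x,0)$ tends to $1$ as $\lambda\to+\infty$ if $s<t$, and to $-1$ if $s>t$. Suppose that $U$ depends only on $e\cdot x+e'x_9$, with $e\in\R^8$ and $e'\in\R$. Then $e\ne0$, because $U(\cdot,0)$ is not constant. The cones $\{s<t\}$ and $\{s>t\}$ are open and symmetric about the origin, so each contains a point with $e\cdot x>0$. The two limits would then be equal, which is absurd.
\end{proof}

\section{Global minimizers in dimension $8$}

We now take $(M,\psi)=(S,\Psi)$, and slide by varying $\e\in(0,\e_0]$, with $\e_0$ small. We write $\underline u_\e$, $m_\e$, $d_\e$ and $\varphi^0_\e$ for the functions of Section 3. They depend continuously on $\e$. The set $\{d_\e\geq0\}$ is the union of the leaves $\lambda S$ with $\lambda\ge\e^{-1}$. Let $d_\C=(s-t)/\sqrt2$ be the signed distance to $\C$. By Theorem \ref{HS} and scaling,
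\begin{equation}\label{gap}
d_\C\ge c\,\e^{-3}r^{-2}\quad\text{in }\{d_\e\ge0\}.
\end{equation}
For large $R$, we prescribe on $\partial B_R$ the boundary values
\[
B=g(\Theta_R(d_\C)),\qquad \Theta_R(z)=z+6R^{-2}\chi\big(z/\log^2R\big)\,\eta_1(z).
\]
Note that $\Theta_R$ is odd, $\Theta_R'\ge1/2$, and $|\Theta_R(z)-z|\le1$.

\begin{lemma}\label{bdry}
If $\e_0$ is small and $R$ is large, then $B\ge\underline u_\e+m_\e/2$ on $\partial B_R$ for all $\e\in(0,\e_0]$.
\end{lemma}

\begin{proof}
By \eqref{order}, it suffices to show that $g(\varphi_\e^0)\le B+m_\e/2$. Let $x\in\partial B_R$. If $d_\e\le-\log^{3/2}\rho$, then $g(\varphi^0_\e)\le-1+m_\e/2$. If $d_\e\ge\log^{3/2}\rho$, then $d_\C\ge d_\e$ gives $B\ge1-m_\e/2$.

Suppose that $|d_\e|<\log^{3/2}\rho$, and let $y\in\e^{-1}S$ be the point nearest to $x$. Then $\rho\approx|y|\approx R$. We claim that
\[
d_\C(x)\ge d_\e(x)+c\,\e^{-3}R^{-2}.
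\]
If $d_\e(x)\le0$, this follows from \eqref{gap} at $y$. If $d_\e(x)>0$, move from $x$ a distance $d_\e(x)$ towards a nearest point of $\C$. The resulting point still lies in $\{d_\e\geq0\}$, and \eqref{gap} at this point proves the claim.

By \eqref{Sest}, $b(y)=6R^{-2}+O_*(\e^{-3}R^{-5}+R^{-3})$. Hence, for large $R$,
\[
\varphi_\e^0=\Theta_R(d_\e)+O_*(\e^{-3}R^{-3})\le\Theta_R(d_\e)+\frac c2\,\e^{-3}R^{-2}\le\Theta_R(d_\C).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main8}]
Let $u_R$ minimize the energy in $B_R$, with boundary values $B$ and $|u_R|\le1$. For fixed $R$ and small $\e$, we have $d_\e\le-c/\e$ and $m_\e\approx\e^5$ on $\overline{B_R}$. Hence $\underline u_\e<-1$ there. By Lemma \ref{bdry} and Proposition \ref{touch}, we can slide $\e$ up to $\e_0$. This gives $u_R\ge\underline u_{\e_0}$.

Let $x^*$ be obtained from $x$ by exchanging $(x_1,\dots,x_4)$ and $(x_5,\dots,x_8)$. Then $-u_R(x^*)$ is a solution with the same boundary values, so it obeys the same bound. Letting $R\to\infty$ along a subsequence, we obtain a global minimizer $u$ with
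\[
\underline u_{\e_0}(x)\le u(x)\le-\underline u_{\e_0}(x^*).
\]
The distance from a point of $\e_0^{-1}S$ to $\C$ tends to zero at infinity. So by \eqref{order}, both bounds differ from $g(d_\C)$ by $o(1)$ as $|x|\to\infty$. In particular, $u$ tends to $1$ along rays in $\{s>t\}$ and to $-1$ along rays in $\{s<t\}$. As in the proof of Theorem \ref{main}, this shows that $u$ is not one-dimensional.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} L. Ambrosio, X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000), 725--739.

\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, Minimal cones and the Bernstein problem, Invent. Math. 7 (1969), 243--268.

\bibitem{C} X. Cabr\'e, Uniqueness and stability of saddle-shaped solutions to the Allen--Cahn equation, J. Math. Pures Appl. 98 (2012), 239--256.

\bibitem{DG} D. Danielli, N. Garofalo, Properties of entire solutions of non-uniformly elliptic equations arising in geometry and in phase transitions, Calc. Var. Partial Differential Equations 15 (2002), 451--491.

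\bibitem{DKW} M. del Pino, M. Kowalczyk, J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, Ann. of Math. 174 (2011), 1485--1569.

\bibitem{Di} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, Nonlinear Anal. 7 (1983), 827--850.

\bibitem{FSV} A. Farina, B. Sciunzi, E. Valdinoci, Bernstein and De Giorgi type problems: new results via a geometric approach, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 741--791.

\bibitem{GG} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998), 481--491.

\bibitem{GT} D. Gilbarg, N. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{Gi} E. Giusti, Minimal Surfaces and Functions of Bounded Variation, Birkh\"auser, 1984.

\bibitem{Gr} A. Grigor'yan, Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds, Bull. Amer. Math. Soc. 36 (1999), 135--249.

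\bibitem{HS} R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem{JM} D. Jerison, R. Monneau, Towards a counter-example to a conjecture of De Giorgi in high dimensions, Ann. Mat. Pura Appl. 183 (2004), 439--467.

\bibitem{K} N. Kamburov, A free boundary problem inspired by a conjecture of De Giorgi, Comm. Partial Differential Equations 38 (2013), 477--528.

\bibitem{LS} S. Lee, L. Sarnataro, A uniqueness theorem for Allen--Cahn global minimizers asymptotic to the Simons cone, arXiv:2611.13435.

\bibitem{LWW1} Y. Liu, K. Wang, J. Wei, Global minimizers of the Allen--Cahn equation in dimension $n\ge8$, J. Math. Pures Appl. 108 (2017), 818--840.

\bibitem{LWW2} Y. Liu, K. Wang, J. Wei, Stability of the saddle solutions for the Allen--Cahn equation, arXiv preprint, January 2020.

\bibitem{LWWW} H. Lu, S. Wang, J. Wei, Y. Wu, Entire monotone solutions of the anisotropic Allen--Cahn equation in dimension 5, arXiv:2608.30904.

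\bibitem{O} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint, September 2026, github.com/openai/math.

\bibitem{PW} F. Pacard, J. Wei, Stable solutions of the Allen--Cahn equation in dimension 8 and minimal cones, J. Funct. Anal. 264 (2013), 1131--1167.

\bibitem{S} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009), 41--78.

\bibitem{SSV} O. Savin, B. Sciunzi, E. Valdinoci, Flat level set regularity of $p$-Laplace phase transitions, Mem. Amer. Math. Soc. 182 (2006), no. 858.

\bibitem{T} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations 51 (1984), 126--150.

\bibitem{V} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, Appl. Math. Optim. 12 (1984), 191--202.

\end{thebibliography}

\end{document}
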